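\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ut}{\underline{t}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\diag}{diag}

\title{The doubling method and Selmer groups of Siegel modular forms}
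\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For level one Siegel eigenforms of any genus and large weight, we bound Bloch--Kato Selmer groups from below by critical values of the standard $L$-function, up to a term which vanishes under Vandiver's conjecture. We assume neither ordinarity nor the nonvanishing modulo $p$ of any Fourier coefficient.
\end{abstract}

\maketitle
\tableofcontents

Let $f$ be a cuspidal Siegel eigenform of genus $n$. The doubling method shows that the critical values of its standard $L$-function $L(s,f)$ are algebraic after division by a period, and that they vary $p$-adically \cite{SLF}. Liu's evaluation of the archimedean zeta integrals \cite{Liu} makes the constants in these statements explicit for all vector weights. The conjecture of Bloch and Kato \cite{BK} says what the resulting numbers should be, namely orders of Selmer groups.

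The usual way to bound such a Selmer group from below is to find a cusp form congruent to the Klingen Eisenstein series of $f$ in genus $n+1$. For $n=1$ see \cite{Kur,Urb,Dum,BBK}, and for examples with $n=2$ see \cite{DIK}. One needs the Eisenstein series, multiplied by the $L$-value, to be nonzero modulo $p$. In general genus, Mizumoto \cite{Miz} bounds its denominators from above, while the congruences of Katsurada--Mizumoto \cite{KM}, like their Hermitian analogues \cite{Tak}, require a hypothesis on a Fourier coefficient. Harris, Li and Skinner \cite{HLS} proposed using theta lifts instead, which raises the same nonvanishing problem. Zhang \cite{Zha} follows that route for $n=2$ and the value at $s=1$ of a quadratic twist. We know of no general lower bound in the literature for $n\geq 3$.

In this paper we prove such a bound in every genus. Fix $n\geq 1$, integers $\mu_1\geq\dots\geq\mu_n=0$ and a real number $\epsilon>0$. We consider the weights and the integers
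\[
 \ut=(t_1,\dots,t_n)=(\mu_1+t,\dots,\mu_n+t),\qquad k\in4\bZ,\quad \epsilon t\leq k\leq t .
\]
Let $\cO$ be the ring of integers of a large $p$-adic field, with normalized valuation $v$. Let $f$ be a cuspidal eigenform of weight $\ut$ for $\Sp(2n,\bZ)$, scaled so that its Fourier coefficients are real algebraic and generate $\cO$. Its congruence number $\eta_f\in\cO$ is defined, up to a unit, by the condition that $\eta_f\langle g,f\rangle/\langle f,f\rangle$ runs over $\cO$ as $g$ runs over the cusp forms with coefficients in $\cO$. Put
\[
 \Lambda(k-n,f)=\frac{\eta_f\,L(k-n,f)}{\pi^{w}\langle f,f\rangle},\qquad w=\sum_{j=1}^nt_j+(n+1)k-\frac{3n(n+1)}{2}.
\]
Let $T_f$ be a stable $\cO$-lattice in the self-dual $(2n+1)$-dimensional Galois representation attached to $f$.

\begin{thm}[Theorem~\ref{thm:Main}]\label{thm:A}
There is a constant $t_0=t_0(n,\mu,\epsilon)$ with the following property. Suppose that $t\geq t_0$, that $p>2t_1+1$, and that the reduction of $T_f$ is absolutely irreducible. Then
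\[
 \len_{\cO}\Sel\big(T_f(n+1-k)\big)\ \geq\ v\big(\Lambda(k-n,f)\big)-\delta,\qquad
 \delta=\sum_{i=1}^{k-n-1}v\big(\#H^2(\bZ[1/p],\bZ_p(2i+1))\big).
\]
If $p$ does not divide the class number of $\bQ(\mu_p)^+$, then $\delta=0$.
\end{thm}

The class number condition is Vandiver's conjecture, which is known for $p<2^{31}$ \cite{HHO}. One expects $\pi^w\langle f,f\rangle/\eta_f$ to be the integrally normalized Deligne period, and the Bloch--Kato conjecture then predicts that the length equals $v(\Lambda(k-n,f))$. Under two further hypotheses we also determine the denominator of the Klingen Eisenstein series.

\begin{thm}[Theorem~\ref{thm:Klingen}]
Suppose in addition that $f$ has scalar weight $k$, that $p$ is regular, and that $\Sel(T_f(n+2-k))=0$. Let $[f]$ be the Klingen Eisenstein series of $f$ in genus $n+1$. Then the Fourier coefficients of $\Lambda(k-n,f)[f]$ generate $\cO$, and this form is congruent to a cusp form modulo $\Lambda(k-n,f)$.
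\end{thm}

The Selmer group in this hypothesis belongs to the neighbouring non-critical value. For a given $f$ it is expected to vanish for almost all $p$.

The results have the following limits. We do not prove the opposite inequality or the finiteness of the Selmer group. We do not treat the critical points with $k\equiv2\bmod4$, and we do not compute $t_0$. Section~\ref{sec:Sel} uses Arthur's classification \cite{Art}, and so rests on the same foundations as that work. Sections~\ref{sec:lift} and~\ref{sec:span} do not use it.

Here is the idea of the proof. We lift $f$ to the even unimodular lattices of rank $2k$. This lift is far from tempered: its Galois representation is the sum of $T_f$ and the powers $\chi^{-e},\dots,\chi^e$ of the cyclotomic character, where $e=k-n-1$. Lifting back multiplies $f$ by $L(k-n,f)\zeta(-1)\zeta(-3)\cdots\zeta(1-2e)$ and by an archimedean integral, which Liu's formulas show to be a $p$-adic unit times a power of $\pi$.

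The advantage of a large orthogonal group is that theta series can be multiplied. We use this to show that they span the cusp forms over $\bZ_{(p)}$ (Theorem~\ref{thm:basis}), so that the lift is nonzero modulo $p$. This is an integral version of B\"ocherer's solution of the basis problem \cite{Boe}. For the integral problem in genus one see \cite{Hida}. It follows that the lift is congruent, modulo the product of $L$-values above, to forms which do not come from genus $n$. Individual congruences of this kind appear in \cite{CL,DF}.

The Galois representation now has $2e+2$ residual constituents, and we must find out which extensions the congruence produces. We look only at extensions of the highest character $\chi^e$. Those by $T_f$ lie in the Selmer group we want. Those by the other characters lie in cyclotomic Selmer groups. By Mazur--Wiles, the odd ones account exactly for $\zeta(-1)\cdots\zeta(1-2e)$, and the even ones give $\delta$. We also need the Galois representations for $\SO(2k)$ to be crystalline although their Hodge--Tate weight $0$ is repeated. This is proved in \S\ref{sec:cris}.\\

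\noindent
\textbf{Notation.} Let $\Gamma=\Sp(2n,\bZ)$. Let $(\rho_\mu,V)$ be a $\bZ$-form of the representation of $\GL(n)$ of highest weight $\mu$, with an integral inner product which is invariant under $\mathrm{U}(n)$. We write $M_t\supset S_t$ for the modular forms and the cusp forms for $\Gamma$ of weight $\rho_\mu\otimes\det^t$ whose Fourier coefficients $a(T)$ lie in $V$. Petersson products use the measure $\det(Y)^{-n-1}dX\,dY$, and $\Phi$ is the Siegel operator. Siegel eigenforms are taken with real coefficients. Satake eigenvalues always refer to the standard representation of the dual group.

We fix an isomorphism $\bC\cong\ol{\bQ}_p$. The fraction field of $\cO$ is $E$, and $\varpi$ is a uniformizer. Our statements are unchanged when $E$ is enlarged, and we enlarge it freely. For a Galois lattice $T$, we write $\Sel(T)=H^1_f(\bQ,T\otimes E/\cO)$ for the Selmer group of \cite{BK}. Throughout,
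\[
 e=k-n-1,\qquad Z_e=\prod_{i=1}^e\zeta(1-2i).
\]

\section{Lifting to even unimodular lattices}\label{sec:lift}

In this section $k$ is any multiple of $4$ with $2n+1<k\leq t$.

\subsection{Theta series with pluri-harmonic coefficients}\label{sec:theta}

Let $L$ be a positive definite even unimodular lattice of rank $2k$. Let $H(L)$ be the module of pluri-harmonic polynomial maps $P:L^n\to V$ with integer coefficients such that $P(gx)=\det(g)^{t-k}\rho_\mu(g)P(x)$ for $g\in\GL(n)$. By \cite{KV}, $H(L)_\bC$ is an irreducible representation of $\SO(2k)$, of highest weight $(t_1-k,\dots,t_n-k,0,\dots,0)$. We give it the Fischer product $(P,P')=P(\partial)P'$, computed in orthonormal coordinates. This product is integral on $H(L)$ because $L$ is unimodular. For $P\in H(L)$,
\[
 \theta_{L,P}(Z)=\sum_{x\in L^n}P(x)\exp\Big(\pi i\sum_{i,j}(x_i,x_j)Z_{ij}\Big)\in M_t .
\]
With $L$ running over the isometry classes, define
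\[
 \cA=\bigoplus_LH(L)^{\OO(L)},\qquad
 (\phi,\phi')=\sum_L\frac{(\phi_L,\phi'_L)}{\#\OO(L)},\qquad
 \Theta\phi=\sum_L\frac{\theta_{L,\phi_L}}{\#\OO(L)} .
\]
A prime $p>2k+1$ divides no $\#\OO(L)$. For such $p$ the pairing on $\cA_\cO$ is integral, and $\Theta(\cA_\cO)$ is the $\cO$-span of all the $\theta_{L,P}$.

The space $\cA_\bC$ consists of level one automorphic forms on $\OO(2k)$. Its Hecke operators commute and are self-adjoint. We recall their relation with $\Theta$ at a prime $q$. Over $\bZ[1/q]$, the Satake isomorphism \cite{Gro} identifies the Hecke algebras of $\OO(2k)$ and $\Sp(2n)$ with the rings of symmetric polynomials in $x_i+x_i^{-1}$, for $i\leq k$ and $i\leq n$ respectively. Let $U'\mapsto U$ be the specialization $x_i=q^{k-i}$ for $i>n$. It is surjective, as one sees by dividing $\prod_{i\leq k}(X-x_i-x_i^{-1})$ by the monic factor with $i>n$. The Eichler commutation relation \cite{Ral} says that
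\begin{equation}\label{eq:Eichler}
 U\theta_{L,P}=\sum_{L'\subset L[1/q]}U'(L,L')\,\theta_{L',P},\qquad U\Theta=\Theta U',
\end{equation}
where $U'(L,L')\in\bZ[1/q]$ is the value of $U'$ on the relative position of $L$ and $L'$. In particular, the $\bZ_{(p)}$-span of the theta series is stable under all Hecke operators away from $p$. We write $T_q$ for the operator on $\cA[1/q]$ whose eigenvalue is the sum of the $2k$ Satake eigenvalues.

\subsection{The doubling identity}

Let $f\in S_t\otimes\bR$ be an eigenform, and let $a_q(f)$ be the sum of its $2n+1$ Satake eigenvalues at $q$. Its lift $\phi_f\in\cA_\bR$ is defined by
\begin{equation}\label{eq:adj}
 (\phi_f,\phi)=\langle\Theta\phi,f\rangle\qquad(\phi\in\cA_\bC).
\end{equation}
By \eqref{eq:Eichler}, $\phi_f$ is a Hecke eigenvector, and its Satake eigenvalues at $q$ are those of $f$ together with $q^{-e},\dots,q^e$. We write $a\sim b$ if $a/b$ is a nonzero rational number involving only primes $\leq2t_1$.

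\begin{prop}\label{prop:doubling}
We have $\Theta\phi_f=c(f)f$ with $c(f)\sim\pi^{-w}Z_e\,L(k-n,f)\neq0$. In particular, $S_t\otimes\bQ\subset\Theta(\cA_\bQ)$.
\end{prop}

\begin{proof}
Let $\omega$ be the Weil representation of $\Sp(2n)\times\OO(2k)$. We use Schwartz functions $\Psi_1,\Psi_2$ at infinity, the characteristic function of $L^n$ at the finite places, and the measure of volume one on $[\OO(2k)]$. Since $k>2n+1$, the Siegel--Weil formula for $\Sp(4n)$ is in the convergent range. Combine it with the unfolding and the unramified computation of the doubling integral \cite{PSR}. For a cusp form $F$ on $\Gamma\backslash\Sp(2n,\bR)$ with the Hecke eigenvalues of $f$, this gives
\[
 \int_{[\OO(2k)]}\theta(g,h;\Psi_1)\,\big\langle F,\theta(\cdot,h;\Psi_2)\big\rangle\,dh
 =L^*\int_{\Sp(2n,\bR)}\langle\Psi_1,\omega(g')\Psi_2\rangle F(gg')\,dg',
\]
where $L^*=L(k-n,f)\big/\big(\zeta(k)\prod_{i=1}^n\zeta(2k-2i)\big)$.

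Take $P\in H(L)_\bR$ with $(P,P)=1$, and put $\Psi(x)=P(x)e^{-\pi\sum_i(x_i,x_i)}$. Let $\Psi_b$ and $F_b$ be the coordinates, in an orthonormal basis of $V_\bR$, of $\Psi$ and of the automorphic form attached to $f$. Each family spans the lowest $K$-type in a copy of the holomorphic discrete series of weight $\ut$ \cite{KV}, and $\Psi_b\mapsto F_b$ extends to an isomorphism between the two copies. Let $d_{\ut}$ be the formal degree. By Schur orthogonality, the archimedean integral for $(\Psi_1,\Psi_2,F)=(\Psi_b,\Psi_{b'},F_{b'})$ equals $d_{\ut}^{-1}\|\Psi_{b'}\|^2F_b(g)$. Sum over $b'$, and apply Schur orthogonality for $\OO(2k,\bR)$ on the left. Up to a power of $2$, we obtain
\[
 \Theta\phi_f=\Big(\sum_L\frac1{\#\OO(L)}\Big)\,L^*\,\frac{\dim H(L)_\bC}{d_{\ut}}\,\|\Psi\|^2\,f .
\]

The coordinates of $P$ are harmonic of degree $\sum t_j-nk$, so $\|\Psi\|^2=2^{-nk}(4\pi)^{nk-\sum t_j}$. The quotient $\dim H(L)_\bC/d_{\ut}$ is evaluated in \cite[\S2.4]{Liu}. We only need that $\dim H(L)_\bC\sim1$ by Weyl's formula, and that
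\[
 d_{\ut}\sim\pi^{-n(n+1)/2}\prod_{i<j}(t_i-t_j-i+j)(t_i+t_j-i-j)\prod_j(t_j-j)\sim\pi^{-n(n+1)/2}.
\]
The mass is $\pm2^{-k}\zeta(1-k)\prod_{i=1}^{k-1}\zeta(1-2i)$, and $\zeta(2a)\sim\pi^{2a}\zeta(1-2a)$ for $a\leq k$. The denominator of $L^*$ therefore cancels all factors of the mass except $Z_e$, and the powers of $\pi$ add up to $\pi^{-w}$. Finally, $L(k-n,f)\neq0$ because its Euler product converges absolutely for $k-n>n+1$.
\end{proof}

\section{Spanning the integral cusp forms}\label{sec:span}

We now replace $\bQ$ by $\bZ_{(p)}$ in the last assertion of Proposition~\ref{prop:doubling}, uniformly in the weight. Products of cusp forms vanish to high order at the boundary, so products alone cannot span. We use Hecke operators to lower the order of vanishing.

\subsection{Orders of vanishing at the boundary}

Let $R$ be the ring of scalar-valued modular forms for $\Gamma$ with integer coefficients and weight divisible by $d$. Here $d$ is even, and is chosen so that $R_\bQ$ is generated in weight $d$. Let $I\subset R$ be the ideal of cusp forms, and let $S=\bigoplus_tS_t$. By the theory of arithmetic compactifications and the $q$-expansion principle \cite[Chapters IV, V]{FC}, $R$ is a finitely generated ring and $S$ is a finitely generated $R$-module.

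We say that a statement holds \emph{eventually} if there is a constant $C$ such that it holds over $\bZ_{(p)}$ in weight $t$ whenever $p>C$ and $t>C$. If an inclusion between finitely generated graded $R$-modules holds over $\bC$ in large weights, then it holds eventually. Indeed, a finitely generated $R$-module which is $\bZ$-torsion is killed by a single nonzero integer.

For $1\leq s\leq n$, let $T^{(s)}$ be the lower right $s\times s$ block of $T$, and put
\[
 \fp_s=\ker(\Phi^s|_R),\qquad \cF_s^D=\{g\in S:\ a(T)=0\text{ whenever }\det T^{(s)}<D\}.
\]
Thus $\fp_1=I$, and $\fp_s$ defines the closure of the stratum of genus $n-s$ in the Satake compactification $X=\mathrm{Proj}\,R_\bC$. We let $\fp_{n+1}$ be the irrelevant ideal and set $\cF_{n+1}^D=S$. Adding a nonzero positive semi-definite matrix to a positive definite one strictly increases the determinant. Hence $\cF_s^D$ is an $R$-submodule.

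\begin{prop}\label{prop:cofinal}
Given $D$, we have $\fp_s^aS\subset\cF_s^D$ for large $a$. Given $a$, for large $D$ we have $\cF_s^D\subset\fp_s^aS$ eventually.
\end{prop}

\begin{proof}
The case $s=n+1$ is clear. For $s\leq n$, the first assertion follows from the remark above, since $\det T^{(s)}\in2^{-s}\bZ$.

For the second assertion we work over $\bC$ and fix the class of $t$ modulo $d$. Let $\varrho:\widetilde X\to X$ be a smooth $\Gamma$-equivariant toroidal compactification at full level $3$. Cusp forms are invariant sections of $\mathcal{E}\otimes\varrho^*\cO(j)$ for a fixed vector bundle $\mathcal{E}$. Up to $\Gamma$, the boundary divisors correspond to finitely many positive semi-definite rational matrices $\beta$. With $\beta$ suitably scaled, the order of a form along such a divisor differs by a constant from $\min\{\Tr(T\beta):a(T)\neq0\}$. After a barycentric subdivision of the fan, the zero set of $\fp_s\cO_{\widetilde X}$ is the union of the divisors with $\operatorname{rank}\beta\geq s$.

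Such a $\beta$ is $\GL(n,\bZ)$-equivalent to a matrix $\geq c\,\diag(0,1_s)$ with $c>0$. For that matrix, $\Tr(T\beta)\geq c\,(\det T^{(s)})^{1/s}$. So, given $a'$, the elements of $\cF_s^D$ are sections of $\fp_s^{a'}\mathcal{E}\otimes\varrho^*\cO(j)$ once $D$ is large. Since $\varrho$ is proper, $\varrho_*(\fp_s^{a'}\mathcal{E})\subset\fp_s^a\varrho_*\mathcal{E}$ for large $a'$ \cite[3.3.2]{EGA}. Take invariants and then global sections, with $j$ large.
\end{proof}

\subsection{Hecke operators at the boundary}

For $1\leq s\leq n$, let $U_s$ be the Hecke operator $g\mapsto\sum_{\gamma\in\Gamma\backslash\Gamma\alpha\Gamma}g|\gamma$, where
\[
 \alpha=\diag(1_{n-s},\,3^{-1}1_s,\,1_{n-s},\,3\cdot1_s).
\]
From now on $3$ is inverted. We write $g_D$ for the part of the Fourier expansion of $g$ with $\det T^{(s)}=D$. For $g\in\cF_s^D$ and $h\in R$ we have $(hg)_D=\Phi^s(h)g_D$.

\begin{prop}\label{prop:U}
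Let $D>0$.
\begin{enumerate}
\item $U_s\cF_j^{9^jD}\subset\cF_j^D$ for every $j$.
\item If $G\in\cF_s^{9^sD}$ and $h\in R$ has weight $b$, then $(U_s(hG))_D=3^{-sb}\,\Phi^s(h)\,(U_sG)_D$.
\item There is an $a_0$ such that, eventually, every $g\in\fp_{s+1}^{a_0}\cF_s^D$ satisfies $g_D=(U_sG)_D$ for some $G\in\cF_s^{9^sD}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P_j$ be the parabolic subgroup of matrices
\[
 \gamma=\begin{pmatrix}*&0&*&*\\ *&A&*&*\\ *&0&*&*\\0&0&0&{}^tA^{-1}\end{pmatrix},\qquad A\in\GL(j).
\]
The coset representatives for $U_s$ can be chosen in $P_j(\bQ)$. Such a $\gamma$ changes the block $T^{(j)}$ to ${}^tAT^{(j)}A$. Since $3\gamma$ is integral, $|\det A|\geq3^{-j}$. This proves (1).

Now let $j=s$ and $G\in\cF_s^{9^sD}$. Only cosets with $3A\in\GL(s,\bZ)$ contribute to $(U_sG)_D$, and we may normalize them so that $3A=1_s$. The matrix $3\gamma$ has rank $s$ modulo $3$, as $3\alpha$ does. Its second block row contains an identity block in a column where all other blocks are zero. So its other rows vanish modulo $3$. This means that $\gamma\in\alpha P_s(\bZ)$. Hence
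\begin{equation}\label{eq:lead}
 (U_sG)_D=\sum_{u}G_{9^sD}\,|\,\alpha u,
\end{equation}
where $u$ runs over a nonempty finite subset of $P_s(\bZ)$. Assertion (2) follows.

By (2), the series $(U_sG)_D$ form an $R$-submodule of $\{g_D:g\in\cF_s^D\}$. The quotient is finitely generated and killed by $\fp_s$. To prove (3), it suffices to show that its support over $\bC$ contains no point $x$ of the open stratum of genus $n-s$.

Let $g\in\cF_s^D$. Then $g|\alpha^{-1}$ is a cusp form for $\Gamma'=\Gamma\cap\alpha\Gamma\alpha^{-1}$, and $\Gamma'\supset P_s(\bZ)$. View $x$ as a point of the standard stratum of genus $n-s$ in the Satake compactification for $\Gamma'$. It does not lie in the closure of any other stratum of that genus. So there is a scalar-valued form $h$ for $\Gamma'$ such that
\[
 \Phi^s(h)(x)\neq0,\qquad\Phi^s(h|\gamma)=0\quad\text{for }\gamma\in\Gamma\smallsetminus\Gamma'.
\]
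The form $\Phi^s(h)$ has level one. Replace $h$ by a high power. Then $\Phi^s(h)\in\Phi^s(R_\bC)$, because $\Phi$ is surjective in large even weights. Moreover, in the sum
\[
 G=\sum_{\gamma\in\Gamma'\backslash\Gamma}\big(h\cdot g|\alpha^{-1}\big)\big|\gamma,
\]
the terms with $\gamma\notin\Gamma'$ involve only $T$ with $\det T^{(s)}>9^sD$. Thus $G\in\cF_s^{9^sD}\otimes\bC$ and $G_{9^sD}=\Phi^s(h)\cdot g_D|\alpha^{-1}$. Since $g_D$ is invariant under $P_s(\bZ)$, \eqref{eq:lead} shows that $(U_sG)_D$ is a nonzero constant times $\Phi^s(h)g_D$. So the class of $g_D$ in the quotient vanishes near $x$.
\end{proof}

\begin{prop}\label{prop:Hecke}
Eventually, $S_t$ is generated by $(IS)_t$ under the operators $U_1,\dots,U_n$.
\end{prop}

\begin{proof}
Call a graded submodule of $S$ \emph{good} if it eventually lies in the span of $IS$ under these operators. We show by induction on $s$ that $\cF_s^D$ is good for some $D$. The case $s=1$ is Proposition~\ref{prop:cofinal}, and the case $s=n+1$ is the assertion.

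To pass from $s$ to $s+1$, we show by descending induction on $D\in2^{-s}\bZ_{>0}$ that $\cF_s^D\cap\cF_{s+1}^{D'}$ is good for some $D'$. This holds for large $D$. It suffices because $\cF_s^{2^{-s}}=S$. So suppose that
\[
 B=\cF_s^{D+2^{-s}}\cap\cF_{s+1}^{D'}
\]
is good. Choose $a$ with $\fp_{s+1}^aS\subset\cF_{s+1}^{9^{s+1}D'}$. Let $g$ and $G$ be as in Proposition~\ref{prop:U}(3), and let $h\in\fp_{s+1}^a$ have weight $b$. Then $hG\in B$. By parts (1) and (2) of that proposition,
\[
 hg-3^{sb}U_s(hG)\in B .
\]
In large weights such products $hg$ span $\fp_{s+1}^{a+a_0}\cF_s^D$, which is therefore good. By the Artin--Rees lemma and Proposition~\ref{prop:cofinal}, it eventually contains $\cF_s^D\cap\cF_{s+1}^{D''}$ for large $D''$.
\end{proof}

\subsection{The integral basis theorem}

\begin{thm}\label{thm:basis}
There is a constant $C=C(n,\mu,\epsilon)$ with the following property. If $p>C$, $t>C$, $k\in4\bZ$ and $\epsilon t\leq k\leq t$, then every element of $S_t$ is a $\bZ_{(p)}$-linear combination of series $\theta_{L,P}$ with $L$ of rank $2k$ and $P\in H(L)$.
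\end{thm}

\begin{proof}
Let $\cT(k,t)$ be the $\bZ_{(p)}$-span of these series. Say that $(k,t)$ is \emph{spanned} if $S_t\subset\cT(k,t)$. Fix a multiple $\kappa>2n+1$ of $4$. Fix a multiple $b\geq\max(\kappa,2\kappa/\epsilon)$ of $4d$ such that $I$ is generated in weights $\leq b$. Since $R_\bQ$ is generated in weight $d$, we have $(IS)_{t+b}=I_bS_t$ eventually. Choose $C_1\geq\kappa$ such that this equality and Proposition~\ref{prop:Hecke} hold for $p,t\geq C_1$.

By Proposition~\ref{prop:doubling}, the following finitely many statements hold for all large $p$.
\begin{itemize}
\item $(k,t)$ is spanned for $C_1\leq t<C_1+b$ and all $k\in4\bZ\cap[\kappa,t]$.
\item $I_b$ lies in the span of the scalar-valued theta series of rank $2k'$ and weight $b$, for all $k'\in4\bZ\cap[\kappa,b]$.
\end{itemize}
Suppose that $(k,t)$ is spanned and $t\geq C_1$. The identity $\theta_{L',P'}\theta_{L,P}=\theta_{L'\oplus L,P'P}$ shows that $\cT(k+k',t+b)$ contains $I_bS_t=(IS)_{t+b}$. It is stable under the $U_s$ by \eqref{eq:Eichler}. Hence $(k+k',t+b)$ is spanned, by Proposition~\ref{prop:Hecke}.

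Write $t=t'+rb$ with $C_1\leq t'<C_1+b$. By induction on $r$, the pair $(k,t)$ is spanned for all $k\in4\bZ\cap[(r+1)\kappa,t]$. For large $t$ we have $(r+1)\kappa\leq\epsilon t/2+\kappa\leq\epsilon t$.
\end{proof}

\subsection{The congruence}\label{sec:cong}

For the rest of the paper, $k\in4\bZ\cap[\epsilon t,t]$ and $p>2t_1+1$. We take $t$ so large that $k\geq2n+4$ and that Theorem~\ref{thm:basis} applies, both as stated and to scalar weights in genus $n+1$. Let $f$ be normalized as in the introduction. Put
\[
 \cA^0=\ker(\Theta|_{\cA_\cO}),\qquad\phi_f^\circ=\eta_f\langle f,f\rangle^{-1}\phi_f .
\]
Let $\bT^0$ be the $\cO$-algebra of endomorphisms of $\cA^0$ generated by the $T_q$ with $q\neq p$.

\begin{prop}\label{prop:cong}
There are a nonzero $c\in\cO$ with $v(c)\geq v(Z_e)+v(\Lambda(k-n,f))$ and an $\cO$-algebra homomorphism
\[
 \bT^0\longrightarrow\cO/c,\qquad T_q\longmapsto a_q(f)+\sum_{|i|\leq e}q^i .
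\]
\end{prop}

\begin{proof}
By Theorem~\ref{thm:basis}, $\Theta(\cA_\cO)\supset S_t\otimes\cO$. By \eqref{eq:adj} and the definition of $\eta_f$, the form $\phi_f^\circ$ therefore pairs to a unit with some element of $\cA_\cO$. So $\phi_f^\circ\notin\varpi\cA_\cO$, and $\phi_0=\varpi^u\phi_f^\circ$ is a primitive element of $\cA_\cO$ for some $u\geq0$. Proposition~\ref{prop:doubling} gives $\Theta\phi_0=cf$, where $c\in\cO$ and
\[
 v(c)=u+v(Z_e)+v(\Lambda(k-n,f)).
\]
We may assume that $v(c)>0$. Use Theorem~\ref{thm:basis} again to write $f=\Theta\phi_1$ with $\phi_1\in\cA_\cO$. Then $\xi=\phi_0-c\phi_1$ is a primitive element of $\cA^0$. Since $\cA^0$ is saturated in $\cA_\cO$, the image of $\xi$ in $\cA^0/c\cA^0$ is an eigenvector with the eigenvalues of $\phi_f$, and it spans a free $\cO/c$-module.
\end{proof}

\section{Constructing Selmer classes}\label{sec:Sel}

\subsection{Arthur parameters}\label{sec:Arthur}

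We use the following consequences of \cite{Art,AMR,Tai19}. In level one they are spelled out in \cite[\S\S8.2, 8.5]{CL}.

\begin{itemize}
\item[(A1)] Every eigenform in $\cA_\bC$ or $S_t\otimes\bC$ has a parameter $\bigoplus_i\pi_i[d_i]$, where $\pi_i$ is a self-dual, everywhere unramified cuspidal representation of $\GL(n_i)$. Its Satake eigenvalues at $q$ are the $\alpha q^{(d_i+1)/2-j}$, with $\alpha$ a Satake eigenvalue of $\pi_i$ and $1\leq j\leq d_i$. The infinitesimal characters are related in the same way. For $\cA_\bC$ the infinitesimal character has the eigenvalues
\begin{equation}\label{eq:weights}
 \pm(t_1-1),\ \dots,\ \pm(t_n-n),\ \pm e,\ \dots,\ \pm1,\ 0,\ 0 .
\end{equation}
\item[(A2)] If some $n_id_i$ is odd, the parameter determines an eigenform in $\cA_\bC$ up to a scalar.
\item[(A3)] A self-dual, everywhere unramified cuspidal representation of $\GL(2n+1)$ with infinitesimal character $\{0,\pm(t_j-j)\}$ is the parameter of an eigenform in $S_t\otimes\bC$.
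\item[(A4)] All $\pi_i$ in (A1) are regular, with at most one exception $\pi$. An exception occurs with $d_i=1$, contains both zeros of \eqref{eq:weights}, and is orthogonal of dimension $N\equiv0\bmod4$. Suppose that $F$ is totally real and cyclic of even degree, and that $\pi_F$ is cuspidal. Let $G'$ be the form of $\SO(N)$ over $F$ which is compact at infinity and split at the finite places. Automorphic representations of $G'$ have parameters as in (A1), and $\pi_F$ is the parameter of an everywhere unramified one.
\end{itemize}

Consider a parameter over a totally real field in which all $\pi_i$ are regular and unramified. It has a semisimple Galois representation, unramified outside $p$, whose Frobenius eigenvalues are the Satake eigenvalues. Above $p$ this representation is crystalline. Its Hodge--Tate weights are given by the infinitesimal character, and its crystalline Frobenius eigenvalues are again the Satake eigenvalues \cite{CH,Car}. It is orthogonal \cite{BCsign}. This applies in particular to $T_f\otimes E$. We shall also use the Jacquet--Shalika bound $q^{-1/2}<|\alpha|<q^{1/2}$ for the Satake eigenvalues of a unitary cuspidal representation at a place of norm $q$.

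\subsection{Extensions of one character}\label{sec:GMA}

We recall \cite[Theorem 1.4.4, Proposition 1.5.1]{BC}. Let $A$ be a reduced henselian noetherian local ring with total ring of fractions $K$. Let $\tau:G\to A$ be a pseudocharacter of dimension $N$, with $N!$ invertible in $A$. Suppose that its reduction is the sum of the traces of pairwise non-isomorphic absolutely irreducible representations $\ol\sigma_i$, of dimensions $N_i$. Then $\tau$ is the trace of a representation $G\to\GL(N,K)$, semisimple over each factor of $K$, under which $A[G]$ has image
\[
 \big(M_{N_i,N_j}(A_{ij})\big)_{i,j},\qquad A_{ii}=A,\quad A_{ij}A_{jl}\subset A_{il}.
\]
The $A_{ij}$ are finitely generated $A$-submodules of $K$. Suppose further that $\tau\equiv\sum\Tr\sigma_i$ modulo an ideal $J$, where $\sigma_i$ lifts $\ol\sigma_i$ to $A/J$. Then $A_{ij}A_{ji}\subset J$ for $i\neq j$, and modulo $J$ the $i$-th diagonal block is isomorphic to $\sigma_i$.

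The next proposition adapts the Fitting ideal argument of Wiles \cite{Wil} to many constituents. Call a representation of $G_\bQ$ \emph{admissible} if it is unramified outside $p$ and crystalline at $p$ with Hodge--Tate weights in $[1-t_1,t_1-1]$.

\begin{prop}\label{prop:lattice}
Let $\sigma_0,\dots,\sigma_m$ be admissible $\cO$-lattices whose reductions are absolutely irreducible and pairwise non-isomorphic. Suppose that $\sigma_0$ has rank one and that the sum $N$ of the ranks is less than $p$. Let $(r_\nu)$ be a finite nonempty family of semisimple admissible representations of dimension $N$, and let $A\subset\prod_\nu\cO$ be a local $\cO$-subalgebra containing the values of $\tau=(\Tr r_\nu)_\nu$. Assume that
\begin{enumerate}
\item for some nonzero $c\in\varpi\cO$, an $\cO$-algebra homomorphism $A\to\cO/c$ sends $\tau$ to $\sum_i\Tr\sigma_i$;
\item no $r_\nu$ has a one-dimensional constituent lifting $\ol\sigma_0$.
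\end{enumerate}
Then $\sum_{i=1}^m\len_\cO\Sel(\sigma_i\otimes\sigma_0^{-1})\geq v(c)$.
\end{prop}

\begin{proof}
Let $J=\ker(A\to\cO/c)$. For $i,j\geq1$, put $J_{ii}=J$, and $J_{ij}=A_{ij}$ if $i\neq j$. Define the finite $\cO/c$-modules
\[
 B_i=A_{i0}\Big/\sum_{j\geq1}J_{ij}A_{j0}\qquad(i\geq1).
\]

{\em Step 1}: $\len B_i\leq\len\Sel(\sigma_i\otimes\sigma_0^{-1})$. The column $\bigoplus_jA_{j0}^{N_j}$ is a lattice in an admissible representation. The relations among the $A_{ij}$ show that $B_i^{N_i}\oplus A/J$ is a Galois quotient of it. This quotient is an extension
\[
 0\longrightarrow\sigma_i\otimes B_i\longrightarrow X_i\longrightarrow\sigma_0/c\longrightarrow0 .
\]
Pushing out gives a map $\mathrm{Hom}_\cO(B_i,c^{-1}\cO/\cO)\to H^1(\bQ,\sigma_i\otimes\sigma_0^{-1}\otimes E/\cO)$.

This map is injective. Let $b_i(g)\in\sigma_i\otimes B_i$ be the $(i,0)$ block of $g$, and suppose that $u(b_i(g))=\sigma_i(g)x-\sigma_0(g)x$ for all $g\in G_\bQ$. Then $cx=0$, because $\ol\sigma_i\otimes\ol\sigma_0^{-1}$ has no invariants. So the identity extends $A$-linearly to $A[G_\bQ]$. Evaluating it on matrices supported in the $(i,0)$ block gives $u=0$.

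The classes so obtained are unramified outside $p$. At $p$, each pushout is an extension of $\sigma_0/c$ by $\sigma_i/c$ which is a subquotient of a lattice in an admissible representation. Since $2t_1-2\leq p-2$, it comes from an extension of Fontaine--Laffaille modules. Such an extension lifts to a crystalline extension of $\sigma_0$ by $\sigma_i$, because $\mathrm{Ext}^1$ is right exact in that category \cite[Lemmas 4.4, 4.5]{BK}, \cite[Proposition 2.2]{DFG}. So the classes lie in the Selmer group.

{\em Step 2}: $\sum_i\len B_i\geq v(c)$. Decompose each $B_i$ into cyclic modules. Index all the summands by $\beta$, so that the summand $\beta$ lies in $B_{i(\beta)}$, has length $s_\beta$, and is generated by the image of $x_\beta\in A_{i(\beta)0}$. Every product $J_{i_1i_2}J_{i_2i_3}\cdots J_{i_li_1}$ along a closed path lies in $J$. Hence $(J_{ij})$ is a topologically nilpotent ideal of the ring $(A_{ij})_{i,j\geq1}$. By Nakayama's lemma, $A_{i0}=\sum_\beta A_{i\,i(\beta)}x_\beta$ for all $i\geq1$. We therefore have relations
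\[
 \varpi^{s_\beta}x_\beta=\sum_\gamma y_{\beta\gamma}x_\gamma,\qquad y_{\beta\gamma}\in J_{i(\beta)i(\gamma)},
\]
in the commutative ring $K$.

If all $x_\beta$ vanished in a factor of $K$, then so would all $A_{i0}$ with $i\geq1$. The corresponding $r_\nu$ would then contain a character lifting $\ol\sigma_0$, contrary to (2). So the linear system has a nonzero solution in every factor of $K$, and
\[
 \det\big(\diag(\varpi^{s_\beta})-(y_{\beta\gamma})\big)=0 .
\]
Expand the determinant, and write each permutation as a product of cycles. Every term other than $\varpi^{\sum s_\beta}$ is a power of $\varpi$ times a nonempty product along closed paths, and so lies in $J$. Hence $\varpi^{\sum s_\beta}\in J\cap\cO=c\cO$.
\end{proof}

\subsection{The crystalline property}\label{sec:cris}

Kisin's interpolation of crystalline periods \cite{Kis} proves crystallinity in irregular weight when the Satake eigenvalues at $p$ are distinct, as in \cite{Jor}. We have no control over those eigenvalues. When an eigenvalue is repeated, we obtain the missing periods from Jordan blocks of a Hecke operator at $p$.

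\begin{prop}\label{prop:cris}
For every eigenform $\phi\in\cA_\bC$ there is a semisimple representation $r_\phi$ of $G_\bQ$, unramified outside $p$, whose Frobenius eigenvalues are the Satake eigenvalues of $\phi$. If $r_\phi$ is multiplicity free, then it is admissible.
\end{prop}

\begin{proof}
One obtains $r_\phi$ by interpolation from regular weights, by applying Step 1 below to $\SO(2k)_{/\bQ}$. For the second assertion, we may assume that the parameter of $\phi$ has an exceptional summand $\pi$, of dimension $N$ and with weights $\pm w_i$, where $w_1>\dots>w_{N/2}=0$.

Choose $a\geq1$ such that $\alpha^{2^a}\neq-1$ for all Satake eigenvalues $\alpha$ of $\pi$ at $p$. Choose a prime $l\equiv1\bmod2^{a+1}$ modulo which $p$ is not a square, and let $F\subset\bQ(\mu_l)$ have degree $2^a$. Then $F$ is totally real, and $p$ is inert in $F$, of norm $Q=p^{2^a}$. Since $F$ is totally ramified at $l$, the base change $\pi_F$ is cuspidal and $r_\phi(G_F)=r_\phi(G_\bQ)$. Let $\Pi$ be the representation of $G'$ given by (A4), and let $r$ be the representation of $G_F$ attached to it in Step 1. It is the complement in $r_\phi|_{G_F}$ of the part coming from the regular summands, so it is multiplicity free. As $F_p/\bQ_p$ is unramified, it suffices to show that $r$ is crystalline with weights $\pm w_i$.

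{\em Step 1}: A family through $\Pi$. We use overconvergent forms on $G'$ of Iwahori level at $p$ \cite{Loe,Tai16}, along the line of parallel weights with infinitesimal character
\[
 w_i(z)=w_i+(N/2+1-i)z .
\]
Choose a slope bound larger than the slopes of all classical forms at $z=0$. Over a small disc $\Delta$ around $0$, the forms of bounded slope make up a finite projective $\cO(\Delta)$-module. Let $U$ be the normalized Iwahori operator of $\diag(p,1,\dots,1,p^{-1})$. On classical forms it is $Q^{w_1(z)}x_1$, where $x_1,\dots,x_{N/2}$ are the standard generators of the Bernstein subalgebra of the Iwahori--Hecke algebra. Let $\bT$ be the $\cO(\Delta)$-algebra of endomorphisms generated by $U$ and the Hecke operators away from $p$.

Call $z\in\Delta\cap(p-1)\bZ$ \emph{regular} if it is sufficiently large. The regular points accumulate at $0$. At such a point all forms in the module are classical. The valuations of their $N$ eigenvalues at $p$ are far apart, so they generate irreducible unramified principal series with regular parameter. Thus $\bT$ acts semisimply at the regular points, and so it is reduced. The Galois representations at these points interpolate to a pseudocharacter $\tau:G_F\to\bT$ \cite[Proposition 7.5.4]{BC}. Its specialization at $\Pi$ defines $r$. The traces of orthogonal representations are characterized by polynomial identities \cite{Pro}, so $r$ is orthogonal. Its determinant is trivial.

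{\em Step 2}: Jordan blocks. Let $\alpha$ be a Satake eigenvalue of $\Pi_p$, of multiplicity $m$. By the choice of $F$, $\alpha\neq-1$. Put $j=m$ if $\alpha\neq1$, and $j=m-1$ if $\alpha=1$. We claim that $x_1$ has a Jordan block of size at least $j$, with eigenvalue $\alpha$, on the Iwahori invariants of $\Pi_p$.

Represent the Satake parameter by a point $s$ of the dual torus with first coordinate $\alpha$. By Macdonald's formula, the matrix coefficient of a Laurent polynomial $h(x_1,\dots,x_{N/2})$ on the spherical vector is a nonzero constant times the value at $s$ of
\begin{equation}\label{eq:Mac}
 \sum_{\sigma\in W}\sigma\Big(h\prod_{\beta>0}\frac{1-Q^{-1}\beta^{-1}}{1-\beta^{-1}}\Big).
\end{equation}
Here $W$ is the Weyl group and $\beta$ runs over the positive roots of the dual group. No numerator vanishes at $s$, by the Jacquet--Shalika bound.

Use logarithmic coordinates $y_i$ centred at $s$. Let $W_s$ be the group generated by the reflections in the roots with $\beta(s)=1$. The factor of $W_s$ involving $y_1$ has type $A_{m-1}$ if $\alpha\neq1$, and type $D_{m/2}$ if $\alpha=1$. In both cases $y_1^{j-1}$ is nonzero in the coinvariant algebra of $W_s$. Indeed, $y_1$ is the hyperplane class of a projective space or a quadric of dimension $j-1$. By Poincar\'e duality there is a homogeneous $h_0$ such that $y_1^{j-1}h_0$ is nonzero in the top degree of that algebra. Equivalently, its antisymmetrization under $W_s$ is a nonzero multiple of the product of the positive roots of $W_s$.

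Choose a Laurent polynomial $h_1$ with leading term $h_0$ at $s$ which vanishes to high order at the other points of $Ws$. For $h=(x_1-\alpha)^{j-1}h_1$, only the stabilizer of $s$ contributes to the value of \eqref{eq:Mac} at $s$. Each coset of $W_s$ in the stabilizer contributes the same nonzero number. Now $h_1$ maps the spherical vector into the generalized $s$-eigenspace, and we have shown that its image is not killed by $(x_1-\alpha)^{j-1}$. This proves the claim.

Consequently there is a homomorphism
\[
 \bT\longrightarrow A'=E[U]/(U-Q^{w_1}\alpha)^j
\]
which sends $z$ to $0$ and $\tau$ to the constant pseudocharacter $\Tr r$.

{\em Step 3}: Periods. Apply \S\ref{sec:GMA} to the local ring $A$ of the rigid space of $\bT$ at this point, with $J=\ker(A\to A')$. Introduce a variable $u_i$ for each constituent of $r$, and put
\[
 B=A\big[A_{ii'}\,u_i/u_{i'}\big]\subset K[u_i^{\pm1}].
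\]
Conjugating by $\diag(u_i)$ gives a representation $G_F\to\GL(N,B)$ with trace $\tau$. The ring $B$ is reduced, flat over $\cO(\Delta)$, and graded by the exponents of the $u_i$. Its part of degree zero is $A$. The ideal generated by the other degrees meets $A$ inside $J$, since that intersection is generated by products along closed paths. So $A\to A'$ extends to a map $B\to A'$, under which the representation becomes $r\otimes A'$.

These finitely generated data spread out to a continuous representation $\widetilde r$ over a reduced affinoid $Y$, flat over $\Delta$, together with an $A'$-point of $Y$ (compare \cite[Lemma 4.3.7]{BC}). The representation $\widetilde r$ is semisimple on a dense Zariski open subset. By flatness, the points of this subset which lie over regular $z$ are Zariski dense in every component through the $A'$-point. Interpolating the Sen polynomial from these points shows that $r$ has Sen weights $\pm w_i$.

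Take the $(\varphi,\Gamma)$-module of $\widetilde r\otimes\chi^{-w_1(z)}$ at $p$, and twist it by the unramified module of rank one on which $\varphi^{2^a}$ acts by $U^{-1}$. Its cohomology is computed, compatibly with base change, by a perfect complex in degrees $[0,2]$ \cite[Theorems 4.4.3, 4.4.5]{KPX}. Locally, write the first differential as a matrix with $b$ columns. At the dense set of points just described, $\widetilde r$ is crystalline and $H^0\neq0$. So all $b\times b$ minors of the matrix vanish near the $A'$-point. The Smith normal form over $A'$ now shows that $H^0$ at the $A'$-point has dimension at least $j$.

Let $D$ be the component of $D_{\mathrm{cris}}(r)$ at one embedding $F_p\to E$. The above $H^0$ embeds in the kernel of $Q^{w_1}\varphi^{2^a}-U$ on $D\otimes A'$. This kernel has the same dimension as the kernel of $(\varphi^{2^a}-\alpha)^j$ on $D$. Summing over $\alpha$ gives $\dim D\geq N-1$.

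{\em Step 4}: The last period. Suppose that $\dim D=N-1$. Over $B_{\mathrm{dR}}$, the space $D$ spans a hyperplane in an orthogonal space with an invariant volume form. If $D$ is nondegenerate, the cross product of a basis of $D$ is a further invariant vector. Otherwise $D=D'\oplus E\,x$, with $D'$ nondegenerate and $x$ spanning the radical. Then the unique isotropic vector $x'\perp D'$ with $(x,x')=1$ is a further invariant vector. So $r$ is de Rham, and hence potentially semistable. On $D_{\mathrm{pst}}(r)$, inertia acts through a finite subgroup of $\SO(N)$ fixing a hyperplane pointwise, so it acts trivially. The monodromy operator is skew-symmetric of rank at most one, so it is zero. Thus $r$ is crystalline.
\end{proof}

\subsection{The lower bound}

Assume from now on that the reduction $\ol T_f$ is absolutely irreducible. Call an eigenform $\phi\in\cA_\bC$ \emph{congruent} if the semisimplified reduction of $r_\phi$ is
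\[
 \ol T_f\oplus\bigoplus_{|i|\leq e}\ol\chi^{\,i}.
\]
These constituents are pairwise non-isomorphic because $2e<p-1$. So $r_\phi$ is admissible by Proposition~\ref{prop:cris}. An admissible character is a power $\chi^a$ with $|a|<t_1$. Hence, for $|i|\leq e$, the only admissible lift of $\ol\chi^{\,i}$ is $\chi^i$.

\begin{prop}\label{prop:split}
Let $\phi$ be congruent.
\begin{enumerate}
\item If $r_\phi$ contains $\chi^a$ with $a\in\{e-1,e\}$, then the parameter of $\phi$ contains $1[2a'+1]$ for some $a'$ with $a\leq a'\leq e$.
\item If $r_\phi$ contains $\chi^e$, then $\phi$ is a multiple of $\phi_{f'}$ for a cuspidal eigenform $f'$ of genus $n$. In particular, $\Theta\phi\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a prime $q\neq p$, the number $q^a$ is a Satake eigenvalue of some $\pi_i[d_i]$. The Jacquet--Shalika bound gives $d_i>2a\geq k$. Since $n_id_i\leq2k$, we get $n_i=1$, and so $\pi_i$ is trivial. Then $d_i$ is odd, because the weights \eqref{eq:weights} are integers. Also $d_i\leq2e+1$, because the reduction of $r_\phi$ has only $2e+1$ constituents of dimension one. This proves (1).

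In case (2), the complement of $\bigoplus_{|i|\leq e}\chi^i$ in $r_\phi$ lifts $\ol T_f$ and is irreducible. So the parameter of $\phi$ is $\pi\oplus1[2e+1]$ with $\pi$ cuspidal. By (A3), $\pi$ is the parameter of a cuspidal eigenform $f'$ of weight $\ut$. The lift $\phi_{f'}$ has the same parameter as $\phi$, and $\Theta\phi_{f'}\neq0$ by Proposition~\ref{prop:doubling}. We conclude by (A2).
\end{proof}

For $1\leq a\leq2e$, the local condition at $p$ for $\Sel(\cO(-a))$ is zero, and $\ol\chi^{\,a}$ is nontrivial on $G_{\bQ_p}$. Poitou--Tate duality therefore gives
\begin{equation}\label{eq:cyc}
 \len_\cO\Sel(\cO(-a))=v\big(\#H^2(\bZ[1/p],\bZ_p(a+1))\big).
\end{equation}
This $H^2$ is finite \cite{Sou}. It vanishes exactly when the $\ol\chi^{\,-a}$-eigenspace of the $p$-class group of $\bQ(\mu_p)$ vanishes. For $a=2i-1$, the right side of \eqref{eq:cyc} equals $v(\zeta(1-2i))$ by Mazur--Wiles \cite{MW}. Thus, with $\delta$ as in Theorem~\ref{thm:A},
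\begin{equation}\label{eq:sum}
 \sum_{a=1}^{2e}\len_\cO\Sel(\cO(-a))=v(Z_e)+\delta,
\end{equation}
and $\delta=0$ if $p$ does not divide the class number of $\bQ(\mu_p)^+$.

\begin{thm}\label{thm:Main}
Let $t$ be large in terms of $n,\mu,\epsilon$. Let $k\in4\bZ\cap[\epsilon t,t]$ and $p>2t_1+1$. If $f$ is a cuspidal eigenform of weight $\ut$ and $\ol T_f$ is absolutely irreducible, then
\[
 \len_\cO\Sel\big(T_f(n+1-k)\big)\geq v\big(\Lambda(k-n,f)\big)-\delta .
\]
\end{thm}

\begin{proof}
Let $c$ be as in Proposition~\ref{prop:cong}. Since $v(Z_e)\geq0$, we may assume that $v(c)>0$. Let $A$ be the local factor of $\bT^0$ through which the map to $\cO/c$ factors. It embeds in a product of copies of $\cO$ indexed by congruent eigenforms $\phi$ with $\Theta\phi=0$. By Chebotarev's theorem, $(\Tr r_\phi)_\phi$ takes values in $A$ and maps to $\Tr T_f+\sum_{|i|\leq e}\chi^i$ in $\cO/c$. By Proposition~\ref{prop:split}(2), none of these $r_\phi$ contains a character lifting $\ol\chi^{\,e}$.

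Apply Proposition~\ref{prop:lattice} with $\sigma_0=\cO(e)$, the other $\sigma_i$ being $T_f$ and the $\cO(i)$ for $-e\leq i<e$. Together with \eqref{eq:sum}, it gives
\[
 \len_\cO\Sel(T_f(-e))+v(Z_e)+\delta\ \geq\ v(c)\ \geq\ v(Z_e)+v(\Lambda(k-n,f)).\qedhere
\]
\end{proof}

\subsection{The Klingen Eisenstein series}

\begin{thm}\label{thm:Klingen}
In the situation of Theorem~\ref{thm:Main}, suppose that $\mu=0$ and $t=k$, that $p$ is regular, and that $\Sel(T_f(n+2-k))=0$. Then the Fourier coefficients of $\Lambda(k-n,f)[f]$ generate $\cO$, and this form is congruent modulo $\Lambda(k-n,f)$ to a cusp form of genus $n+1$ with coefficients in $\cO$.
\end{thm}

\begin{proof}
Here $\cA$ is the module of functions on the classes of lattices, and $\cA_\cO$ is self-dual. Let $\Theta'$ be the theta map to genus $n+1$, so that $\Phi\Theta'=\Theta$. Let $\cA_\fm$ be the orthogonal direct summand of $\cA_\cO$ belonging to the congruent eigenforms. As $p$ is regular, $Z_e$ is a unit and all the groups in \eqref{eq:cyc} vanish. Also $\Sel(\cO(1))=0$, by Kummer theory.

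Let $\phi$ be a congruent eigenform such that $r_\phi$ does not contain $\chi^e$. Suppose that $r_\phi$ does not contain $\chi^{e-1}$ either. Then Proposition~\ref{prop:lattice} applies to the single representation $r_\phi$, with $c=\varpi$ and $\sigma_0=\cO(e-1)$. All the Selmer groups in its conclusion vanish, which is a contradiction. So $r_\phi$ contains $\chi^{e-1}$, and Proposition~\ref{prop:split}(1) gives
\[
 r_\phi=r'\oplus\bigoplus_{|i|<e}\chi^i .
\]
The representation $r'$ is self-dual and does not contain $\chi^e$, so it has no constituent of dimension one. A constituent of dimension two would lift $\ol\chi^{\,e}\oplus\ol\chi^{\,-e}$. This is excluded by Proposition~\ref{prop:lattice}, because $\Sel(\cO(-2e))=0$. Hence $r'$ is irreducible. The proof of Proposition~\ref{prop:split}(2), in genus $n+1$, now shows that $\phi$ is the lift of a cusp form of genus $n+1$. Thus $\Theta'\phi\neq0$ and $\Theta\phi=0$.

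Together with Proposition~\ref{prop:split}(2), this shows that $\Theta'$ is injective on $\cA_\fm$ and that $\Theta(\cA_\fm)\subset S_k\otimes\cO$. The second fact and \eqref{eq:adj} imply that $\phi_f^\circ$ pairs integrally with $\cA_\cO$. So $u=0$ in the proof of Proposition~\ref{prop:cong}, and $\Theta\phi_f^\circ=cf$, where $c$ is a unit times $\Lambda(k-n,f)$.

Lifts of cusp forms of genus $n+1$ lie in $\ker\Theta$, which is orthogonal to $\phi_f^\circ$. Hence $\Theta'\phi_f^\circ$ is orthogonal to all cusp forms. Its image under $\Phi$ is $cf$, so $\Theta'\phi_f^\circ=c[f]$. In particular, $c[f]$ has coefficients in $\cO$. If $c$ is a unit, we are done.

Otherwise choose $\phi_1\in\cA_\fm$ with $\Theta\phi_1=f$, and put $\xi=\phi_f^\circ-c\phi_1$. This is a primitive element of $\cA_\fm$, and $\Theta'\xi$ is a cusp form congruent to $c[f]$ modulo $c$. Suppose that $\Theta'\xi$ is divisible by $\varpi$. By Theorem~\ref{thm:basis} in genus $n+1$, and projection to $\cA_\fm$, we can write $\Theta'\xi=\varpi\Theta'\xi'$ with $\xi'\in\cA_\fm$. Injectivity gives $\xi=\varpi\xi'$, a contradiction. So $c[f]$ is nonzero modulo $\varpi$.
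\end{proof}

\begin{thebibliography}{AMR18}

\bibitem[AMR18]{AMR} N.~Arancibia, C.~M{\oe}glin and D.~Renard. Paquets d'Arthur des groupes classiques et unitaires. {\em Ann. Fac. Sci. Toulouse Math.}, 27, 2018.

\bibitem[Art13]{Art} J.~Arthur. {\em The endoscopic classification of representations}. Amer. Math. Soc. Colloq. Publ. 61, 2013.

\bibitem[BBK25]{BBK} T.~Berger, J.~Brown and K.~Klosin. Klingen Eisenstein series congruences and modularity. arXiv:2501.10327.

\bibitem[BC09]{BC} J.~Bella\"iche and G.~Chenevier. {\em Families of Galois representations and Selmer groups}. Ast\'erisque 324, 2009.

\bibitem[BC11]{BCsign} J.~Bella\"iche and G.~Chenevier. The sign of Galois representations attached to automorphic forms for unitary groups. {\em Compos. Math.}, 147, 2011.

\bibitem[BK90]{BK} S.~Bloch and K.~Kato. $L$-functions and Tamagawa numbers of motives. In {\em The Grothendieck Festschrift, I}. Birkh\"auser, 1990.

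\bibitem[B\"oc83]{Boe} S.~B\"ocherer. \"Uber die Fourier-Jacobi-Entwicklung Siegelscher Eisensteinreihen I, II. {\em Math. Z.}, 183, 1983, and 189, 1985.

\bibitem[Car14]{Car} A.~Caraiani. Monodromy and local-global compatibility for $l=p$. {\em Algebra Number Theory}, 8, 2014.

\bibitem[CH13]{CH} G.~Chenevier and M.~Harris. Construction of automorphic Galois representations, II. {\em Camb. J. Math.}, 1, 2013.

\bibitem[CL19]{CL} G.~Chenevier and J.~Lannes. {\em Automorphic forms and even unimodular lattices}. Springer, 2019.

\bibitem[DF20]{DF} N.~Dummigan and D.~Fretwell. Automorphic forms for some even unimodular lattices. arXiv:2003.08703.

\bibitem[DFG04]{DFG} F.~Diamond, M.~Flach and L.~Guo. The Tamagawa number conjecture of adjoint motives of modular forms. {\em Ann. Sci. \'Ecole Norm. Sup.}, 37, 2004.

\bibitem[DIK11]{DIK} N.~Dummigan, T.~Ibukiyama and H.~Katsurada. Some Siegel modular standard $L$-values, and Shafarevich--Tate groups. {\em J. Number Theory}, 131, 2011.

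\bibitem[Dum01]{Dum} N.~Dummigan. Symmetric square $L$-functions and Shafarevich--Tate groups. {\em Experiment. Math.}, 10, 2001.

\bibitem[EGA]{EGA} A.~Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie. {\em Publ. Math. IH\'ES}, 11, 1961.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai. {\em Degeneration of abelian varieties}. Springer, 1990.

\bibitem[Gro98]{Gro} B.~Gross. On the Satake isomorphism. In {\em Galois representations in arithmetic algebraic geometry}. Cambridge Univ. Press, 1998.

\bibitem[HHO17]{HHO} W.~Hart, D.~Harvey and W.~Ong. Irregular primes to two billion. {\em Math. Comp.}, 86, 2017.

\bibitem[Hid05]{Hida} H.~Hida. The integral basis problem of Eichler. {\em Int. Math. Res. Not.}, 2005.

\bibitem[HLS05]{HLS} M.~Harris, J.-S.~Li and C.~Skinner. The Rallis inner product formula and $p$-adic $L$-functions. In {\em Automorphic representations, $L$-functions and applications: progress and prospects}. de Gruyter, 2005.

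\bibitem[Jor12]{Jor} A.~Jorza. $p$-adic families and Galois representations for $\mathrm{GSp}(4)$ and $\GL(2)$. {\em Math. Res. Lett.}, 19, 2012.

\bibitem[Kis03]{Kis} M.~Kisin. Overconvergent modular forms and the Fontaine--Mazur conjecture. {\em Invent. Math.}, 153, 2003.

\bibitem[KM12]{KM} H.~Katsurada and S.~Mizumoto. Congruences for Hecke eigenvalues of Siegel modular forms. {\em Abh. Math. Semin. Univ. Hambg.}, 82, 2012.

\bibitem[KPX14]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao. Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules. {\em J. Amer. Math. Soc.}, 27, 2014.

\bibitem[Kur79]{Kur} N.~Kurokawa. Congruences between Siegel modular forms of degree two. {\em Proc. Japan Acad. Ser. A}, 55, 1979.

\bibitem[KV78]{KV} M.~Kashiwara and M.~Vergne. On the Segal-Shale-Weil representations and harmonic polynomials. {\em Invent. Math.}, 44, 1978.

\bibitem[Liu19]{Liu} Z.~Liu. The doubling archimedean zeta integrals for $p$-adic interpolation. arXiv preprint, 2019.

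\bibitem[Liu20]{SLF} Z.~Liu. $p$-adic $L$-functions for ordinary families on symplectic groups. {\em J. Inst. Math. Jussieu}, 19, 2020.

\bibitem[Loe11]{Loe} D.~Loeffler. Overconvergent algebraic automorphic forms. {\em Proc. Lond. Math. Soc.}, 102, 2011.

\bibitem[Miz96]{Miz} S.~Mizumoto. On integrality of Eisenstein liftings. {\em Manuscripta Math.}, 89, 1996.

\bibitem[MW84]{MW} B.~Mazur and A.~Wiles. Class fields of abelian extensions of $\bQ$. {\em Invent. Math.}, 76, 1984.

\bibitem[Pro76]{Pro} C.~Procesi. The invariant theory of $n\times n$ matrices. {\em Adv. Math.}, 19, 1976.

\bibitem[PSR87]{PSR} I.~Piatetski-Shapiro and S.~Rallis. $L$-functions for the classical groups. In Lecture Notes in Math. 1254. Springer, 1987.

\bibitem[Ral82]{Ral} S.~Rallis. Langlands' functoriality and the Weil representation. {\em Amer. J. Math.}, 104, 1982.

\bibitem[Sou79]{Sou} C.~Soul\'e. $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale. {\em Invent. Math.}, 55, 1979.

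\bibitem[Ta\"i16]{Tai16} O.~Ta\"ibi. Eigenvarieties for classical groups and complex conjugations in Galois representations. {\em Math. Res. Lett.}, 23, 2016.

\bibitem[Ta\"i19]{Tai19} O.~Ta\"ibi. Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups. {\em J. Eur. Math. Soc.}, 21, 2019.

\bibitem[Tak26]{Tak} N.~Takeda. Congruences between Klingen-Eisenstein series and cusp forms on $\mathrm{U}_{n,n}$. arXiv:2603.08626.

\bibitem[Urb01]{Urb} E.~Urban. Selmer groups and the Eisenstein-Klingen ideal. {\em Duke Math. J.}, 106, 2001.

\bibitem[Wil90]{Wil} A.~Wiles. The Iwasawa conjecture for totally real fields. {\em Ann. of Math.}, 131, 1990.

\bibitem[Zha18]{Zha} X.~Zhang. Special $L$-values and Selmer groups of Siegel modular forms of genus 2. arXiv:1811.02031.

\end{thebibliography}
\end{document}
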